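\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\LL}[1]{\|#1\|_{L_2}}

\begin{document}

\title{The restricted isometry threshold for time-frequency structured random matrices}
\author{Claude}
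\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the largest sparsity for which a finite Gabor system with a Rademacher or Steinhaus window has the restricted isometry property. With high probability, the restricted isometry constant $\delta_s$ of the $n\times n^2$ synthesis matrix is small if $s\le c\,n/(\log n\log\log n)$, and is at least $1$ if $s\ge C\,n/(\log n\log\log n)$. The best earlier sufficient condition was $s\le c\,n/\log^4 n$. The proof combines a new bound for chaos processes with covering estimates that use the additive structure of $\Z_n^2$.
\end{abstract}

\noindent\textbf{Key words:} compressive sensing, Gabor system, chaos process, additive energy.

\section{Introduction and statements of results}

A sparse vector can be computed from few linear measurements when the measurement matrix nearly preserves the length of all sparse vectors. For matrices with independent Gaussian entries, the required number of measurements is known up to a constant. For the structured matrices that arise in applications, the known necessary and sufficient conditions usually differ by several logarithmic factors.

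This paper concerns the matrix formed by all time-frequency shifts of one random vector in $\C^n$. Pfander, Rauhut and Tropp \cite{PRT} proved its restricted isometry property (RIP) for sparsity $s\le c\,n^{2/3}/\log^2n$. Krahmer, Mendelson and Rauhut \cite{KMR} reached $s\le c\,n/\log^4n$. We show that the true order of the threshold is $n/(\log n\log\log n)$. In particular, it is smaller than the threshold $n/\log n$ of a Gaussian matrix of the same size.

Section~\ref{sec:cs} fixes terminology, and Section~\ref{sec:main} contains the main result, Theorem~\ref{thm:main}. An application and earlier work are discussed in Sections~\ref{sec:appl} and~\ref{sec:prev}. Section~\ref{sec:exp} derives the expectation bound from covering estimates and a chaos estimate, which are proved in Sections~\ref{sec:cover} and~\ref{sec:chaos}. Section~\ref{sec:prob} gives the tail bound and the lower bound.

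Throughout, $c$ and $C$ are positive universal constants that may change from line to line, and $n$ exceeds a universal constant.

\subsection{Compressive sensing}\label{sec:cs}

A vector is $s$-sparse if at most $s$ of its entries are nonzero. The restricted isometry constant of a matrix $\Psi$ is
\[
\delta_s=\max\big\{\,\big|\|\Psi x\|_2^2-1\big| : x \text{ is $s$-sparse},\ \|x\|_2=1\big\}.
\]
It is nondecreasing in $s$. If $\delta_{2s}<4/\sqrt{41}$, then $\ell_1$-minimization recovers every $s$-sparse $x$ from $\Psi x$, and the recovery is stable under noise and under deviations from sparsity \cite[Theorem 6.12]{FR}.

\subsection{Time-frequency structured measurement matrices}\label{sec:main}

Let $\omega=e^{2\pi i/n}$. For $\lambda=(k,l)\in\Z_n^2$, the time-frequency shift $\pi(\lambda)$ acts on $\C^n$ by $(\pi(\lambda)h)_q=\omega^{lq}h_{q-k}$, with indices modulo $n$. Let $\epsilon\in\C^n$ be a Rademacher or a Steinhaus sequence: its entries are independent and uniform on $\{\pm1\}$ or on the unit circle, respectively. The Gabor synthesis matrix $\Psi_g\in\C^{n\times n^2}$ with window $g=n^{-1/2}\epsilon$ has the columns $\pi(\lambda)g$, $\lambda\in\Z_n^2$.

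\begin{theorem}\label{thm:main}
Let $\delta_s$, $1\le s\le n$, be the restricted isometry constant of $\Psi_g$. Set
\[
\Theta=\frac{s\log n\,\log(n/s)}{n}\quad\text{if }\ \log n\le \frac ns\le e^{\sqrt{\log n}},
\qquad \Theta=\frac{s\log^2n}{n}\quad\text{otherwise.}
\]
\begin{enumerate}
\item[(a)] We have $\E\,\delta_s\le C\max\{\sqrt\Theta,\Theta\}$.
\item[(b)] For $u\ge1$, with probability at least $1-e^{-u}$,
\[
\delta_s\le C\max\big\{\sqrt{\Theta+us/n},\ \Theta+us/n\big\}.
\]
\item[(c)] If $s\le n/3$, then with probability at least $1-Cn^{-c}$,
\[
\delta_s\ge c\,\frac{s\log n\,\log(n/s)}{n}-1 .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $1/\log n\le\delta<1$. If
\[
n\ge C\delta^{-2}\,s\log n\,\log\log n,
\]
then $\delta_s\le\delta$ with probability at least $1-n^{-\log\log n}$. If $n\le c\,s\log n\log\log n$, then $\delta_s\ge1$ with probability at least $1-Cn^{-c}$.
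\end{corollary}

To obtain the corollary, apply (b) to the largest and (c) to the smallest admissible $s$, and use monotonicity. For these two values, $\log n\le n/s\le\log^4n$. Part (b) also shows that $n\ge C\delta^{-2}s\log^2n$ suffices for every $\delta\in(0,1)$. The corollary is sharp for each fixed $\delta$. We do not claim that the logarithmic factors remain optimal when $\delta$ tends to zero with $n$.

\subsection{Application in wireless communications and radar}\label{sec:appl}

A channel or radar scene with $s$ scatterers is modelled by an operator $\sum_\lambda x_\lambda\pi(\lambda)$ with $s$-sparse $x$. The index $\lambda$ records a delay and a Doppler shift \cite{HS,PRTa}. The response to the probe $g$ is $\Psi_gx$. By Corollary~\ref{cor:main}, one random probe stably identifies all channels with at most $c\,n/(\log n\log\log n)$ scatterers. The lower bound concerns the RIP only, and does not exclude recovery at larger sparsity.

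\subsection{Relation with previous work}\label{sec:prev}

Coherence estimates give the RIP for $s$ up to about $\sqrt n$ \cite{PRTa}. One fixed sparse vector can be recovered for $s\le c\,n/\log n$ \cite{PR}. The RIP was proved for $n\ge Cs^{3/2}\log^3n$ in \cite{PRT}, and for
\[
n\ge C\delta^{-2}s\log^2s\,\log^2n
\]
in \cite{KMR}. To our knowledge the latter was the best available condition. It was extended to windows with heavier tails in \cite{DSUW}.

For randomly sampled rows of an $N\times N$ Fourier matrix, Haviv and Regev \cite{HR} lowered the row count of Rudelson and Vershynin \cite{RV} to $s\log^2s\log N$. Burstein, Iosevich and Krause \cite{BIK} recently obtained $s\log s\log(N/s)$, which matches the lower bound of \cite{BLLMR} for Walsh matrices. These arguments use independent rows, which $\Psi_g$ does not have. The idea of charging all scales to one relative entropy potential appears in \cite{BIK}, and we use it in another form in Lemma~\ref{lem:emp}.

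We start from the chaos process of \cite{PRT,KMR}. Lemma~\ref{lem:emp} combines Maurey's empirical method \cite{Carl} with Talagrand's greedy partitioning \cite{Tal}. Lemma~\ref{lem:unif} removes a logarithm through noncommutativity, in the spirit of \cite{BBvH}. Besides published results, we use two recent preprints: van Handel's convex order comparison \cite{vH} and Raghavan's bound in the Freiman--Ruzsa theorem \cite{Rag}. Both are stated where they are needed.

\section{Expectation of the restricted isometry constants}\label{sec:exp}

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. A contraction is a matrix with $\|A\|\le1$. For an $s$-sparse unit vector $x$, put
\[
A(x)=\frac1{2\sqrt s}\sum_\lambda x_\lambda\pi(\lambda).
\]
The matrices $n^{-1/2}\pi(\lambda)$ form an orthonormal basis of $\C^{n\times n}$, so $\|A(x)\|_F^2=n/(4s)$. Since $\|x\|_1\le\sqrt s$, the matrix $A(x)$ lies in the convex hull of the $N=4n^2$ unitaries $\zeta\pi(\lambda)$, $\zeta\in\{\pm1,\pm i\}$.

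For each support of size $s$, choose a $1/4$-net of the unit sphere with at most $9^{2s}$ points. Let $\cA_s$ consist of the matrices $A(x)$ with $x$ in one of these nets. Then $|\cA_s|\le(81n^2)^s\le e^N$, and the usual net argument for Hermitian forms gives
\begin{equation}\label{eq:delta}
\delta_s\le\frac{8s}{n}\max_{A\in\cA_s}\big|\|A\epsilon\|_2^2-\|A\|_F^2\big| .
\end{equation}
We measure the size of a set of matrices by a version of Talagrand's functional $\gamma_{2,2}$ \cite{Tal},
\[
\gamma_{2,2}(\cA)=\inf\,\sup_{A\in\cA}\Big(\sum_{t\ge0}2^t\dist(A,\cN_t)^2\Big)^{1/2}.
\]
Here distances are in the operator norm, and the infimum is over sequences of sets of matrices with $|\cN_t|\le2^{2^t}$. The bound of \cite{KMR} involves the larger sum $\sum_t2^{t/2}\dist(A,\cN_t)$. For subsets of a convex hull, the square sum is enough.

\begin{theorem}\label{thm:chaos}
Let $N\ge16$, and let $\cA$ be a set of at most $e^N$ complex matrices in the convex hull of $N$ contractions. Put $R=\max_{A\in\cA}\|A\|_F$, $\gamma=\gamma_{2,2}(\cA)$ and
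\[
\Gamma^2=\gamma^2+\log N\cdot\log(R+\gamma+\log N).
\]
If $\epsilon$ is a Rademacher or Steinhaus sequence, then for all $p\ge1$,
\[
\Big\|\max_{A\in\cA}\big|\|A\epsilon\|_2^2-\|A\|_F^2\big|\Big\|_{L_p}\le C(\Gamma+\sqrt p)(R+\Gamma+\sqrt p).
\]
\end{theorem}

We need two covering estimates.

\begin{lemma}\label{lem:general}
Every finite subset $\cA$ of the convex hull of the matrices $\zeta\pi(\lambda)$ satisfies $\gamma_{2,2}(\cA)\le C\log n$.
\end{lemma}

\begin{lemma}\label{lem:sharp}
If $\log n\le n/s\le e^{\sqrt{\log n}}$, then $\gamma_{2,2}(\cA_s)^2\le C\log n\,\log(n/s)$.
\end{lemma}

We can now prove Theorem~\ref{thm:main}(a). For $\cA_s$ we have $R^2=n/(4s)$. In the range of Lemma~\ref{lem:sharp}, the quantity $R+\gamma+\log N$ is at most $Cn/s$, and in all cases it is at most $Cn$. The two lemmas therefore give $\Gamma^2\le C\Theta n/s$. By \eqref{eq:delta} and Theorem~\ref{thm:chaos},
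\begin{equation}\label{eq:moments}
\|\delta_s\|_{L_p}\le C\max\big\{\sqrt{\Theta+ps/n},\ \Theta+ps/n\big\},\qquad p\ge1 .
\end{equation}
The case $p=1$ is the assertion.

\begin{remark}
Lemma~\ref{lem:general} uses no group structure. Hence $n\ge C\delta^{-2}s\log^2n$ suffices for Gabor systems over any abelian group of order $n$. Over $\Z_2^d$ this order is sharp.

Indeed, consider the $2^{d(d-1)/2}$ vectors $\psi=n^{-1/2}(-1)^Q$, where $Q(z)=\sum_{i<j}a_{ij}z_iz_j$. Their mutual distances are at least $1$, so \eqref{eq:sudakov} below gives $\E\max_\psi|\ip{\epsilon}{\psi}|\ge c\log n$. Each $\psi$ is an eigenvector of $n$ time-frequency shifts, so $1+\delta_s\ge s|\ip g\psi|^2$. Thus $\E\delta_s\ge c\,s\log^2n/n-1$. The proof of Lemma~\ref{lem:sharp} must therefore use the arithmetic of $\Z_n$.
\end{remark}

\section{Proof of covering number estimates}\label{sec:cover}

We write $D(\mu\|\nu)$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information. We use freely their convexity and data processing properties, the chain rule, and the inequality
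\begin{equation}\label{eq:DV}
\int f\,d\mu\le D(\mu\|\nu)+\log\int e^f d\nu .
\end{equation}

We also use the matrix Bernstein inequality with intrinsic dimension \cite[Section 7.3]{Tropp}. Let $Z_a$ be independent centered random matrices with $\|Z_a\|\le b$. If $\|\sum_a\E(Z_aZ_a^*+Z_a^*Z_a)\|\le v$ and $\sum_a\E\|Z_a\|_F^2\le e^pv$ with $p\ge1$, then
\begin{equation}\label{eq:bern}
\E\Big\|\sum_aZ_a\Big\|\le C(\sqrt{pv}+pb).
\end{equation}
Consequently, independent matrices with $\|Z_a\|\le b$ and $\E\|Z_a\|_F^2\le e^pb^2$ satisfy
\begin{equation}\label{eq:maurey}
\E\Big\|\frac1k\sum_{a=1}^k(Z_a-\E Z_a)\Big\|\le Cb\sqrt{p/k},
\end{equation}
the case $k<p$ being trivial. For $n\times n$ matrices, $p=\log n$ is always allowed.

\subsection{Time-frequency analysis on $\C^n$}

With $[(k,l),(k',l')]=lk'-kl'$, we have
\begin{equation}\label{eq:comm}
\pi(\lambda)\pi(\lambda')=\omega^{[\lambda,\lambda']}\pi(\lambda')\pi(\lambda),
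\end{equation}
and both sides are unimodular multiples of $\pi(\lambda+\lambda')$. For a probability measure $q$ on $\Z_n^2$, let $\hat q(z)=\sum_\lambda q(\lambda)\omega^{[z,\lambda]}$. Given $M\ge1$ and an integer $p\ge2$, call $q$ \emph{$(M,p)$-uniform} if
\[
\max q\le \frac Mn\qquad\text{and}\qquad\big|\{z:|\hat q(z)|>p^{-12}\}\big|\le\frac{n}{Mp^{13}} .
\]

\begin{lemma}\label{lem:unif}
\begin{enumerate}
\item[(a)] If $q$ is $(M,p)$-uniform and $|y_\lambda|\le q(\lambda)$, then $\|\sum_\lambda y_\lambda\pi(\lambda)\|\le2p^{-3}$.
\item[(b)] Let $k\ge p^5$. Let $(\lambda_a,\zeta_a)$, $a\le k$, be independent pairs, where $|\zeta_a|=1$ and each $\lambda_a$ has an $(M,p)$-uniform law. Put $Z=\sum_a\varepsilon_a\zeta_a\pi(\lambda_a)$ with independent Rademacher signs $\varepsilon_a$. Then every fixed orthogonal projection $\Pi$ of rank at most $e^{2p}$ satisfies
\[
\E\|Z\Pi\|+\E\|\Pi Z\|\le C\sqrt k .
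\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $v$ be a unit vector. Write $vv^*=n^{-1}\sum_zc_z\pi(z)$, where $|c_z|\le1$ and $\sum|c_z|^2=n$. By Cauchy--Schwarz and \eqref{eq:comm},
\begin{align*}
\Big\|\sum_\lambda y_\lambda\pi(\lambda)v\Big\|_2^4
&\le\sum_{\lambda,\lambda'}q(\lambda)q(\lambda')|\ip{\pi(\lambda)v}{\pi(\lambda')v}|^2
=\Big\|\sum_\lambda q(\lambda)\pi(\lambda)vv^*\pi(\lambda)^*\Big\|_F^2\\
&=\frac1n\sum_z|\hat q(z)|^2|c_z|^2\le p^{-24}+p^{-13}.
\end{align*}

(b) By Jensen's inequality and rotation invariance, we may replace the coefficients $\varepsilon_a\zeta_a$ by independent standard complex Gaussians. Wick's formula gives
\begin{equation}\label{eq:wick}
\E(Z^*Z)^p=\sum_{\tau\in S_p}\ \sum_{a\in\{1,\dots,k\}^p}\E\prod_{i=1}^p\pi(\lambda_{a_i})^*\pi(\lambda_{a_{\tau(i)}}).
\end{equation}
By \eqref{eq:comm}, the product $\prod_i\pi(\mu_i)^*\pi(\mu_{\tau(i)})$ is the scalar $\omega^{\sum_{i<j}c_{ij}[\mu_i,\mu_j]}$. Here $(c_{ij})$ is an antisymmetric matrix with entries in $\{0,\pm1\}$ that depends only on $\tau$. Let $2h(\tau)$ be its rank over $\mathbb Q$.

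This matrix has a nonsingular $h\times h$ submatrix with disjoint row and column sets. To see this, take a nonsingular principal submatrix of order $2h$. In the permutation expansion of its Pfaffian, fix the row indices and sum over the column indices. This writes the Pfaffian as a linear combination of minors of the required kind.

Suppose that $a$ has $p-r$ distinct entries. Deleting the at most $2r$ positions with repeated entries, we find a nonsingular submatrix of order $h'=\max(h-2r,0)$. Its rows and columns belong to distinct independent variables $\mu_i$ and $\mu_j'$. Condition on all other variables. By Cauchy--Schwarz, the squared modulus of the conditional expectation of the scalar is at most
\[
\E\prod_{j}\Big|\hat q_j\Big(\sum_ic_{ij}(\mu_i-\tilde\mu_i)\Big)\Big|,
\]
where $q_j$ is the law of $\mu_j'$ and $\tilde\mu$ is an independent copy of $\mu$.

Bound $|\hat q_j|$ by $p^{-12}$ plus the indicator of its exceptional set, and expand the product. For any $u$ columns there are $u$ rows that give a nonzero minor, of modulus at most $p^{u/2}$ by Hadamard's inequality. By the Smith normal form, the induced map of $(\Z_n^2)^u$ has fibres of size at most $p^u$. So the $u$ arguments are all exceptional with probability at most
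\[
\Big(p\cdot\frac Mn\cdot\frac n{Mp^{13}}\Big)^u=p^{-12u}.
\]
The expected product is thus at most $(2p^{-12})^{h'}$.

Fix a prime $m\in[p,2p]$. Since $2p^{-12}\le m^{-4}$, the term $(\tau,a)$ in \eqref{eq:wick} has modulus at most $m^{4r-2h(\tau)}$. Revealing the entries of $a$ one at a time, we get $\sum_am^{4r}\le(k+pm^4)^p\le(17k)^p$.

To sum over $\tau$, consider $W=m^{-1}\sum_{\lambda\in\Z_m^2}G_\lambda\pi(\lambda)$ in dimension $m$, with independent standard complex Gaussians $G_\lambda$. This matrix has independent Gaussian entries of variance $1/m$, so $\E\|W\|^{2p}\le C^p$. In Wick's formula for $m^{-1}\E\Tr(W^*W)^p$, the permutation $\tau$ contributes the average of $\exp(2\pi i\sum_{j,j'} c_{jj'}x_jy_{j'}/m)$ over $x,y\in\Z_m^p$. This average is $m^{-\rho}$, where $\rho\le2h(\tau)$ is the rank modulo $m$. Hence $\sum_\tau m^{-2h(\tau)}\le C^p$.

It follows that $\E(Z^*Z)^p$ is a scalar of size at most $(Ck)^p$. Therefore
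\[
\E\|Z\Pi\|^{2p}\le\E\Tr\big(\Pi(Z^*Z)^p\big)\le e^{2p}(Ck)^p .
\]
The matrix $\E(ZZ^*)^p$ is also a scalar and has the same trace, which gives the bound for $\Pi Z$.
\end{proof}

\subsection{The empirical method and proof of Lemma \ref{lem:general}}

Let $\Omega$ be a finite set with a contraction $a(o)$ attached to each $o\in\Omega$. For a probability measure $\mu$ on $\Omega$, put $\bar\mu=\sum_o\mu(o)a(o)$. We say that a convex set $\cM$ of such measures has \emph{rate} $\sigma$ if two conditions hold. First, $\|\bar\mu\|\le\sigma$ on $\cM$. Second, for every $k\ge1$ there is a matrix-valued estimator $\hat a_k$ on $\Omega^k$ with
\[
\int\|\hat a_k-\bar\mu\|\,d\mu^{\otimes k}\le\sigma/\sqrt k\qquad\text{for all }\mu\in\cM .
\]
Unless stated otherwise, $\hat a_k$ is the empirical mean.

\begin{lemma}\label{lem:emp}
Let $\cM$ have rate $\sigma$, and let $\cA$ be finite. Suppose that each $A\in\cA$ equals $\bar\mu_A$ for some $\mu_A\in\cM$, and that $D(\mu_A\|\nu_A)\le H$ for a probability measure $\nu_A$. Let $\tau_j:\Omega\to\Omega$, $j\ge0$, be maps, acting on measures by push-forward, such that
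\begin{enumerate}
\item[(i)] $\tau_j\circ\tau_{j'}=\tau_j$ for $j\le j'$;
\item[(ii)] $\tau_j\mu\in\cM$ and $\|\overline{\tau_j\mu}-\bar\mu\|\le2^{-j-1}$ for all $\mu\in\cM$;
\item[(iii)] $\tau_j\nu_A$ takes at most $\exp(2^{3j/2}\sigma^2H)$ values as $A$ varies.
\end{enumerate}
Then $\gamma_{2,2}(\cA\cup\{0\})^2\le C(\sigma^2H+1)$.
\end{lemma}

If $\nu_A$ does not depend on $A$, then the identity maps satisfy (i)--(iii).

\begin{proof}
Let $r_j=2^{-j}$ and
\[
f_j(A)=\inf\{D(\mu\|\tau_j\nu_A):\mu\in\cM,\ \|\bar\mu-A\|\le r_j\}.
\]
Testing with $\tau_j\mu_A$ shows that $0\le f_j\le H$. Put $f_j=0$ for $j<0$.

We build nested partitions of $\cA$ in which each cell of level $j$ lies within $4r_j$ of its center. Level $0$ has one cell, with center $0$. To reach level $j$, first split each cell according to $\tau_j\nu_A$. In each part, repeatedly take a remaining point with the least value of $f_j$ as a center, and remove the remaining points within $4r_j$ of it. Let $i_j(A)$ be the round in which $A$ is removed. We claim that
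\begin{equation}\label{eq:growth}
r_j^2\log i_j(A)\le10\sigma^2\big(f_j(A)-f_{j-6}(A)\big)+2r_j^2 .
\end{equation}

Write $i=i_j(A)$ and $\nu=\tau_j\nu_A$, and let $\eta>0$. Choose $\mu_1,\dots,\mu_i\in\cM$ with means within $r_j$ of the first $i$ centers and with $D(\mu_l\|\nu)\le f_j(A)+\eta$. Their average $\mu$ lies in $\cM$, and $\|\bar\mu-A\|\le17r_j$. By (i), (ii) and data processing, $D(\mu\|\nu)\ge f_{j-6}(A)$. Hence
\[
\frac1i\sum_lD(\mu_l\|\mu)=\frac1i\sum_lD(\mu_l\|\nu)-D(\mu\|\nu)\le f_j(A)-f_{j-6}(A)+\eta .
\]
The left side is the mutual information between a uniform index $l$ and one sample from $\mu_l$. It is nonnegative, which settles the case $i=1$.

If $i\ge2$, the means $\bar\mu_l$ are more than $2r_j$ apart, so $r_j\le\sigma$. By Markov's inequality, $k=\lceil4\sigma^2/r_j^2\rceil\le5\sigma^2/r_j^2$ samples identify $l$ with probability at least $1/2$. Fano's inequality gives
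\[
\tfrac12\log i-\log2\le k\big(f_j(A)-f_{j-6}(A)+\eta\big),
\]
and \eqref{eq:growth} follows.

Let $m_j$ be the number of values in (iii). Give the level $j$ cell of $A$ the cost
\[
c_j(A)=\sum_{1\le j'\le j}\log_2\big(4m_{j'}\,i_{j'}(A)^2\big).
\]
Summing \eqref{eq:growth} and using (iii), we get $\sum_jr_j^2c_j(A)\le C(\sigma^2H+1)$. The sum of $2^{-\text{cost}}$ over all cells of positive level is at most $\sum_{j\ge1}(\pi^2/24)^j<1$. So the set $\cN_t$ of centers of cells of cost at most $2^t$ has at most $2^{2^t}$ elements, and it contains $0$. If $c_j(A)\le2^t<c_{j+1}(A)$, then $\dist(A,\cN_t)\le4r_j$. Therefore
\[
\sum_t2^t\dist(A,\cN_t)^2\le32\sum_{j\ge0}r_j^2c_{j+1}(A)\le C(\sigma^2H+1).\qedhere
\]
\end{proof}

Let $\Omega_0=\Z_n^2\times\{\pm1,\pm i\}$ be the set of \emph{signed points}, with $a(\lambda,\zeta)=\zeta\pi(\lambda)$. By \eqref{eq:maurey}, the set of all probability measures on $\Omega_0$ has rate $C\sqrt{\log n}$. Their entropy relative to the uniform measure is at most $\log(4n^2)$. Lemma~\ref{lem:emp} now proves Lemma~\ref{lem:general}.

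\subsection{Measures of large additive energy}

We use the following results for finite subsets of an abelian group, with $\kappa\ge16$.
\begin{enumerate}
\item[(A1)] (Balog--Szemer\'edi--Gowers, see \cite{TV}.) If $a+b=c+d$ has at least $|B_0|^3/\kappa$ solutions in $B_0$, then some $B\subset B_0$ satisfies $|B|\ge\kappa^{-C}|B_0|$ and $|B+B|\le\kappa^C|B|$.
\item[(A2)] (Pl\"unnecke--Ruzsa, see \cite{TV}; Sanders \cite{San}.) If $|B+B|\le\kappa|B|$, then $|3B-2B|\le\kappa^5|B|$. Moreover, $2B-2B$ contains a coset progression of rank at most $\log^C\kappa$ and size at least $\exp(-\log^C\kappa)|B|$.
\item[(A3)] (Raghavan \cite{Rag}.) Let $|B+B|\le\kappa|B|$ and $d_0=C\log\kappa\log\log\kappa$. Then $B$ is covered by at most $e^{d_0}$ translates of a set $P(Q)=F+\phi(Q\cap\Z^r)$ of size at most $e^{d_0}|B|$. Here $r\le d_0$, $F$ is a subgroup, $\phi$ is a homomorphism, and $Q\subset\R^r$ is a symmetric convex body.
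\end{enumerate}
A coset progression of rank $r$ is the sum of a subgroup and $r$ arithmetic progressions. Every subgroup of $\Z_n^2$ has two generators, so $\Z_n^2$ contains at most $n^{3r+6}$ such sets.

\begin{lemma}\label{lem:inverse}
There are translation invariant families $\cT_1\subset\cT_2\subset\cdots$ of subsets of $\Z_n^2$, with $\log|\cT_d|\le C(d\log n+d^3)$, such that the following holds. Let $\mu$ be a probability measure with $\|\mu*\mu\|_2\ge\|\mu\|_2/\kappa$, where $\kappa\ge16$, and put $m=\|\mu\|_2^{-2}$.
\begin{enumerate}
\item[(a)] Some subset $B$ of the support of $\mu$ satisfies $\mu(B)\ge\kappa^{-C}$, $|B|\le\kappa^Cm$ and $|B+B|\le\kappa^C|B|$.
\item[(b)] If $d\ge C\log\kappa\log\log\kappa$, then some $T\in\cT_d$ satisfies $|T|\le e^dm$ and $\mu(T)\ge e^{-d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is a standard level set argument. Let $B_0=\{(8\kappa)^{-2}\le m\mu\le8\kappa\}$. The part of $\mu$ above this range has mass at most $1/(8\kappa)$. The part below it has $\ell_2$ norm at most $\|\mu\|_2/(8\kappa)$. By Young's inequality, $\mu_0=\mu1_{B_0}$ satisfies $\|\mu_0*\mu_0\|_2\ge\|\mu\|_2/(2\kappa)$. Thus $B_0$ has at least $\kappa^{-C}m^3$ additive quadruples, and $\kappa^{-C}m\le|B_0|\le\kappa^Cm$. Now apply (A1).

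(b) Apply (A3) to $B$. Call two sets equivalent if each is covered by $C^r$ translates of the other. It suffices to show that $P(Q)$ is equivalent to a member of a fixed list of at most $\exp(Cr^3)\,n^{C(r+1)}$ sets. We then let $\cT_d$ consist of all translates of the listed sets with $r\le d$.

If $Q$ is covered by $k$ translates of a symmetric convex body $Q'$, then it is covered by $5^rk$ translates of $Q'/2$. Hence $P(Q)$ is covered by $5^rk$ translates of $P(Q')$. So equivalent bodies give equivalent sets. By Milman's theorem \cite[Chapter 7]{Pis}, every symmetric convex body is equivalent to an ellipsoid, and we may assume that $Q$ is one. In a reduced basis of $\Z^r$ \cite{LLL},
\[
Q=\Big\{x:\sum_j\beta_j^2\Big(x_j+\sum_{i>j}U_{ji}x_i\Big)^2\le1\Big\},\qquad|U_{ji}|\le\tfrac12,\quad\beta_{j+1}\ge\beta_j/2 .
\]

As long as the last $\beta_j$ exceeds $1$, the last coordinate vanishes on $Q\cap\Z^r$, and we drop it. Next let $j_0$ be maximal with $\beta_1,\dots,\beta_{j_0}<1/(rn)$. Given the later coordinates, we can choose $x_{j_0},\dots,x_1$ in any prescribed residue classes modulo $n$ so that the first $j_0$ terms sum to at most $1$. Delete these terms and coordinates, and adjoin the images of the corresponding basis vectors to $F$. The resulting set lies between $P(Q)$ and $P(2Q)$.

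All remaining $\beta_j$ now lie in $[2^{-r}/(rn),2^r]$. Let $U$ be the unitriangular matrix with entries $U_{ji}$, and let $\beta=\operatorname{diag}(\beta_j)$. Round the $U_{ji}$ to multiples of $32^{-r}$, with error matrix $E$. The entries of $U^{-1}$ are at most $2^r$ in modulus, and $\beta_j/\beta_i\le2^r$ for $j<i$. Hence $\|\beta EU^{-1}\beta^{-1}\|\le r^28^{-r}\le1/2$. So this rounding changes the norm with unit ball $Q$ by a factor of at most $2$. The same holds when each $\beta_j$ is then rounded to a power of $2$.

There are at most $\exp(Cr^3)(Cr+C\log n)^r$ rounded ellipsoids, and at most $n^{2r+4}$ choices of $\phi$ and $F$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:sharp}, Part I}

Put $K=n/s$ and $\ell=\log K$, so that $\log\log n\le\ell\le\sqrt{\log n}$. We split the support of an $s$-sparse unit vector $x$ into a negligible part $S^0$ and three further parts.

Let $w(\lambda)=|x_\lambda|/\sqrt s$, a measure of total mass at most $1$. For a subset $U$ of the support, write
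\[
w_U=\frac{w1_U}{w(U)},\qquad A_U=\frac1{2\sqrt s}\sum_{\lambda\in U}x_\lambda\pi(\lambda).
\]
Since $\sum w(\lambda)^2=1/s$, the points with $w(\lambda)>K^2/n$ have total mass at most $1/K$. Move them to $S^0$. Let $d=\lceil C_0\ell\rceil$, where the constant $C_0\ge1$ is chosen in Step 3.

\emph{Step 1.} As long as some $T\in\cT_d$ with $|T|\le e^dn$ contains remaining points of mass at least $e^{-d}$, remove these points. This produces at most $e^d$ disjoint sets $S_i\subset T_i$. Call their union $S^1$.

\emph{Step 2.} Let $U$ be the remaining set and $p_0=\lceil\log n\rceil\le2K$. If $w(U)\le1/K$, move $U$ to $S^0$ and stop. If $w_U$ is $(K^3,p_0)$-uniform, put $S^3=U$ and stop. Otherwise $\max w_U\le K^3/n$, and the failure of uniformity gives
\[
\|w_U*w_U\|_2^2=n^{-2}\sum_z|\hat w_U(z)|^4\ge K^{-C}/n .
\]
By Lemma~\ref{lem:inverse}(a) there is $B\subset U$ with
\begin{equation}\label{eq:piece}
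w(B)\ge K^{-C_1},\qquad|B+B|\le K^{C_1}|B| ,
\end{equation}
where $C_1$ does not depend on $C_0$. Remove $B$ and repeat Step 2. Let $S^2$ be the union of the pieces $B$.

By (A2), each piece has a coset progression $P_B\subset2B-2B$ of rank at most $\ell^{C_2}$ and size at least $\exp(-\ell^{C_2})|B|$, for a constant $C_2\ge1$. Put $M=K^{C_1+2}$ and $p_1=\lceil\ell^{C_2+1}\rceil$.

\emph{Step 3: each $w_B$ is $(M,p_1)$-uniform.} We have $\max w_B\le M/n$. Suppose that uniformity fails. As in the asymmetric Balog--Szemer\'edi--Gowers theorem \cite{TV}, we apply the pigeonhole principle to iterated sums. Let $\mu_j$ be the $2^j$-fold convolution power of $w_B$. For $2^j\le\sqrt\ell$,
\[
\frac Mn\ge\|\mu_j\|_2^2=n^{-2}\sum_z|\hat w_B(z)|^{2^{j+1}}\ge\frac{p_1^{-24\sqrt\ell-13}}{Mn}\ge\frac1{KMn}.
\]
So one of these measures satisfies $\|\mu_j*\mu_j\|_2\ge\|\mu_j\|_2/\kappa$ with $\log\kappa=C\ell/\log\ell$. This gain offsets the iterated logarithm in (A3), since $\log\kappa\log\log\kappa\le C\ell$.

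If $C_0$ is large, Lemma~\ref{lem:inverse}(b) applies with $\lfloor d/2\rfloor$ in place of $d$. It gives $T\in\cT_d$ with $|T|\le e^{d/2}KMn\le e^dn$ and $\mu_j(T)\ge e^{-d/2}$. Since $\mu_j$ is an average of translates of $w_B$, some translate $T'$ of $T$ has $w(B\cap T')\ge K^{-C_1}e^{-d/2}\ge e^{-d}$. This contradicts the termination of Step 1.

\emph{Step 4: ordering $S^1$.} A \emph{cluster} is a subset of $S^1$ covered by at most $e^{14d}$ translates of one $T_i$, called its shape. Let $k_0=\lceil e^{2d}\rceil$ and $R_0=S^1$. For $1\le k\le k_0$, let $U_k$ be a cluster of largest mass in $R_{k-1}$, and put $R_k=R_{k-1}\setminus U_k$.

Every cluster in $R_k$ has mass at most $w(U_k)\le1/k$. Each $S_i\cap R_k$ is a cluster, so $w(R_{k_0})\le(1-e^{-d})^{k_0}\le1/K$. We claim that
\begin{equation}\label{eq:tail}
\|A_V\|\le2k^{-2/3}\qquad\text{for all }V\subset R_k,\ 1\le k\le k_0 .
\end{equation}

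Fix $i$. Remove from $V$ its intersection with a translate of $T_i$ as long as some such intersection has mass above $e^{-14d}$. The removed points form a cluster $V_i$. Put $A_i=A_{V\cap S_i}$. The coefficient of $\pi(z)$ in $A_i^*A_{V\setminus V_i}$, and in $A_{V\setminus V_i}A_i^*$, has modulus at most
\[
\sum_{\lambda\in S_i}w(\lambda)\,(w1_{V\setminus V_i})(\lambda+z)\le K^2e^{-14d}/n .
\]
These moduli sum to at most $1$, so both products have Frobenius norm at most $Ke^{-7d}$. Therefore
\[
\|A_V\|^3=\Big\|\sum_iA_VA_i^*A_V\Big\|\le\sum_i\big(w(V_i)^2w(S_i)+2Ke^{-7d}\big)\le k^{-2}+2e^{-5d}\le3k^{-2},
\]
which proves \eqref{eq:tail}.

Finally, split each $U_k$ into at most $e^{14d}$ \emph{cells}, each contained in a translate of the shape of $U_k$. Move $R_{k_0}$ and all cells of mass below $e^{-18d}$ from $S^1$ to $S^0$. These cells have total mass at most $e^{-d}\le1/K$. Now $w(S^0)\le4/K$, and every remaining cell $V$ satisfies $\max w_V\le e^{20d}/n$.

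\subsection{Proof of Lemma \ref{lem:sharp}, Part II}

Let $\cA^i$ be the set of matrices $A_{S^i}$, as $x$ runs through the nets that define $\cA_s$. Adding four nets of index $t-2$ gives a net of index $t$, so
\[
\gamma_{2,2}(\cA_s)\le2+2\sum_{i=0}^3\gamma_{2,2}(\cA^i).
\]
It remains to prove $\gamma_{2,2}(\cA^i)^2\le C\ell\log n$ for each $i$. For $i=0$, Lemma~\ref{lem:general} and scaling give $\gamma_{2,2}(\cA^0)\le C\log n/K\le C$.

For $i\ge1$ we use Lemma~\ref{lem:emp}. An empty part gives the zero matrix and can be ignored. Attach to each $\lambda\in S^i$ a random sign in $\{\pm1,\pm i\}$ with mean $x_\lambda/(2\sqrt s\,w_{S^i}(\lambda))$. This is possible because the prescribed mean has modulus at most $1/2$. A signed point drawn from $w_{S^i}$ then has mean $A_{S^i}$. To a tuple of signed points we attach the average of their matrices.

For $T\subset\Z_n^2$, let $\nu_{T,t}$ be the law of $t$ independent uniform signed points in a uniformly random translate of $T$. If $\theta$ is a law on $\Omega_0$ whose marginal $q$ on $\Z_n^2$ is supported in a translate of $T$, then
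\begin{equation}\label{eq:block}
D(\theta^{\otimes t}\|\nu_{T,t})\le2\log n+t\log(4|T|\max q),\qquad\|\bar\theta\|_F^2\le n\max q .
\end{equation}

\emph{The set $\cA^3$.} Let $\cM$ be the convex hull of the laws on $\Omega_0$ with $(K^3,p_0)$-uniform marginal. For $k<p_0^5$, the zero estimator has error at most $2/\sqrt k$, by Lemma~\ref{lem:unif}(a). For $k\ge p_0^5$ use the empirical mean. Symmetrize, condition on the mixture components of the samples, and apply Lemma~\ref{lem:unif}(b) with $\Pi$ the identity. Thus $\cM$ has rate $C$. With the uniform reference measure, we get $\gamma_{2,2}(\cA^3)^2\le C\log n$.

\emph{The set $\cA^1$.} Put $t=\lceil\log n/d\rceil$ and $\Omega=\{*\}\cup(\{1,\dots,k_0\}\times\Omega_0^t)$, with $a(*)=0$. Let $\cM$ be the set of measures $\mu$ with two properties:
\begin{itemize}
\item $\mu$ is a mixture of the point mass at $*$ and of laws with a fixed index and $t$ independent points from some $\theta$, where $\|\bar\theta\|_F^2\le e^{20d}$;
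\item for $1\le k<k'\le k_0$, the contribution to $\bar\mu$ of the outcomes with index in $(k,k']$ has norm at most $2k^{-2/3}$.
\end{itemize}
This set is convex. Apply \eqref{eq:maurey} to the points given the mixture components, and then to the matrices $\bar\theta$. This gives the rate $C\sqrt{\log n/t}+C\sqrt d\le C\sqrt d$.

To sample from $\mu_A$, choose a cell $V$ with probability proportional to its mass. Record the index of its cluster and $t$ independent signed points from $w_V$. Then $\mu_A\in\cM$ by \eqref{eq:tail} and \eqref{eq:block}.

To sample from $\nu_A$, choose a uniform index $k$ and then draw from $\nu_{T,t}$, where $T$ is the shape of $U_k$. By convexity and \eqref{eq:block},
\[
D(\mu_A\|\nu_A)\le\log k_0+2\log n+Ctd\le C\log n=:H .
\]

Let $\tau_j$ send the outcomes with index above $\lceil8\cdot2^{3j/2}\rceil$ to $*$, and fix the others. Conditions (i) and (ii) of Lemma~\ref{lem:emp} hold by the definition of $\cM$. The measure $\tau_j\nu_A$ depends only on the first $\lceil8\cdot2^{3j/2}\rceil$ shapes. Since $\ell\le\sqrt{\log n}$, we have $\log|\cT_d|\le Cd\log n$. So (iii) holds after enlarging the constant in $H$, and $\gamma_{2,2}(\cA^1)^2\le Cd\log n$.

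\emph{The set $\cA^2$.} Write $p=p_1$, and put $t_1=p^5$ and $t_2=\lceil\log n\rceil$. Consider a piece $B$ and its progression $P=P_B$. Draw $z\in B-P$ with probability $w_B(z+P)/|P|$, and let $q_z$ be $w_B$ conditioned on $z+P$. Then $\E q_z=w_B$. By \eqref{eq:piece}, (A2) and $|B|\le n$,
\begin{equation}\label{eq:dense}
\E\max q_z\le\frac{M\,|B-P|}{n\,|P|}\le\frac{K^C}{|P|}\le\frac{e^{p/2}}n .
\end{equation}
The last step uses $|B|\ge n/M$.

A sample from $\mu_A$ consists of $t_1t_2$ signed points and is drawn in three stages. First choose a piece $B$ with probability proportional to its mass. Then choose $t_1$ independent translates $z$. For each of them, choose $t_2$ independent signed points from $q_z$.

The reference measure $\nu$ is the average of $\nu_{P,t_2}^{\otimes t_1}$ over all coset progressions $P$ of rank at most $\ell^{C_2}$. By \eqref{eq:block}, \eqref{eq:dense} and Jensen's inequality,
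\[
D(\mu_A\|\nu)\le C\ell^{C_2}\log n+t_1(2\log n+Ct_2\ell)\le Ct_1\ell\log n .
\]

Let $\cM$ be the convex hull of all laws $(\E\,\theta^{\otimes t_2})^{\otimes t_1}$, where $\theta$ is a random law on $\Omega_0$ such that $\E\|\bar\theta\|_F^2\le e^{p/2}$ and $\E\theta$ has an $(M,p)$-uniform marginal. By Step 3 and \eqref{eq:dense}, it contains $\mu_A$. It suffices to show that $\cM$ has rate $C/\sqrt{t_1}$. Lemma~\ref{lem:unif}(a) gives $\|\bar\mu\|\le2p^{-3}\le2/\sqrt{t_1}$.

Split the error of the mean of $k$ samples according to the three stages. The conditional means after the first stage have norm at most $2p^{-3}$ and squared Frobenius norm at most $e^{p/2}$. By \eqref{eq:maurey}, this stage contributes $Cp^{-3}\sqrt{p/k}=C/\sqrt{kt_1}$. The third stage contributes $C\sqrt{\log n/(kt_1t_2)}\le C/\sqrt{kt_1}$.

For the second stage, condition on the first. We then have $k'=kt_1$ independent contractions $Y_a=\bar\theta_a$. After symmetrization, we must show that
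\[
\E\Big\|\sum_a\varepsilon_aY_a\Big\|\le C\sqrt{k'}.
\]
Let $\Pi$ be the spectral projection of $\sum_a\E(Y_aY_a^*+Y_a^*Y_a)$ for the eigenvalues above $k'/p$. Its rank is at most $2pe^{p/2}\le e^{2p}$. By \eqref{eq:bern} with $v=k'/p$,
\[
\E\Big\|\sum_a\varepsilon_a\Pi^\perp Y_a\Pi^\perp\Big\|\le C(\sqrt{k'}+p)\le C\sqrt{k'} .
\]
Each $Y_a$ is the conditional mean of a matrix $\zeta_a\pi(\lambda_a)$, where $\lambda_a$ has an $(M,p)$-uniform law. So Jensen's inequality and Lemma~\ref{lem:unif}(b) bound the expected norms of $\sum_a\varepsilon_aY_a\Pi$ and $\sum_a\varepsilon_a\Pi Y_a$ by $C\sqrt{k'}$. This proves the rate.

Lemma~\ref{lem:emp} gives $\gamma_{2,2}(\cA^2)^2\le C\ell\log n$, which completes the proof of Lemma~\ref{lem:sharp}.

\section{Proof of the chaos estimate}\label{sec:chaos}

\subsection{Reduction to Gaussian vectors}

Let $G,G'$ be independent standard real Gaussian vectors. We derive Theorem~\ref{thm:chaos} from the following statement.

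\begin{proposition}\label{prop:core}
Let $N\ge16$ and $J=\lceil\log_2N\rceil$. Let $\cA$ be a set of at most $e^N$ matrices, of Frobenius norm at most $R$, in the convex hull of real contractions $A_1,\dots,A_N$. Suppose that for $0\le t<J$ it is covered by $2^{2^t}$ balls of radius $\rho_t$, where $\sum_t2^t\rho_t^2\le\Gamma_0^2$ and $\Gamma_0\ge1$. Put
\begin{gather*}
W^2=\E\max_{A\in\cA}\|AG\|_2^2,\qquad\Lambda=R+W+\Gamma_0+\log N,\\
L=\lceil4\log_2\Lambda\rceil,\qquad\Gamma_1^2=\Gamma_0^2+L\log N.
\end{gather*}
Then $\E\max_{A\in\cA}\ip{AG}{AG'}\le C\Gamma_1(R+W+\Gamma_1)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:chaos}]
Since $|\epsilon_j|=1$, the chaos has no diagonal terms. By decoupling \cite[Theorem 8.11]{FR}, it suffices to bound the $L_p$ norm of $\max_A|\ip{A\epsilon}{A\epsilon'}|$, where $\epsilon'$ is an independent copy of $\epsilon$.

The vector $\epsilon$ is a constant multiple of a conditional expectation of a complex Gaussian vector. By Jensen's inequality we may replace $\epsilon,\epsilon'$ by such vectors. The real and imaginary parts of the process then have the same law. Identifying $\C$ with $\R^2$, we are left with $F=\max_A|\ip{AG}{AG'}|$ for real matrices.

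Choose nets with $\sum_t2^t\dist(A,\cN_t)^2\le\gamma^2+1$ on $\cA$. For $t<J$, round $2^t\dist(A,\cN_t)^2$ up to a positive multiple of $(\gamma^2+1)/J$. The multipliers sum to at most $2J$, so at most $4^J$ sequences occur. This splits $\cA$ into at most $4^J$ classes, each satisfying the hypothesis of the proposition with $\Gamma_0^2=2(\gamma^2+1)$.

Consider one class. By symmetry, $\E F\le2\E\max_A\ip{AG}{AG'}+R$. Moreover,
\[
\|AG\|_2^2-\|AG'\|_2^2=\ip{A(G+G')}{A(G-G')},
\]
which gives $W^2\le R^2+2\E F$. The proposition now yields $W\le C(R+\Gamma_1)$. Since $\Gamma_1\le\Gamma_0+\log N+C\log\Lambda$, we get $\Lambda\le C(R+\Gamma_0+\log N)$, and hence $\Gamma_1\le C\Gamma$. Thus $W\le C(R+\Gamma)$ and $\E F\le C\Gamma(R+\Gamma)$.

The function $F$ is Lipschitz in $G$ with constant $\max_A\|AG'\|_2$, and this constant is $1$-Lipschitz in $G'$. The function $\E_GF$ is $W$-Lipschitz in $G'$. Gaussian concentration gives
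\[
\|F\|_{L_p}\le\E F+C\sqrt p\,(W+\sqrt p).
\]
To combine the $4^J$ classes, apply this with $p+J$ in place of $p$, and use $J\le C\Gamma^2$.
\end{proof}

\subsection{A filtration with subgaussian conditional laws}

A random vector $Y$ is \emph{subgaussian with variance $\tau$} if $\E e^{\ip{u}{Y-\E Y}}\le e^{\tau\|u\|_2^2/2}$ for all $u$. Its covariance matrix then has norm at most $\tau$. We write $\LL Y^2=\E\|Y\|_2^2$. We use two coupling results, enlarging the probability space when needed.
\begin{enumerate}
\item[(G1)] (Talagrand's transport inequality \cite{TalT}, applied conditionally.) If $Z$ takes finitely many values, there is a standard Gaussian vector $G_Z$, independent of $Z$, with $\LL{G-G_Z}^2\le2I(Z;G)$. In particular, $\LL{\E[G|Z]}^2\le2I(Z;G)$.
\item[(G2)] (van Handel \cite[Theorem 1.1 and Corollary 1.2]{vH}.) If $Y$ is subgaussian with variance $4$, it can be coupled with a standard Gaussian vector $G^\circ$ so that $Y-\E Y=C_*\E[G^\circ|Y]$. Here $C_*>0$ is universal.
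\end{enumerate}

The next lemma is a form of the optimality conditions from rate distortion theory and maximum likelihood for mixtures \cite{Lin}.

\begin{lemma}\label{lem:spread}
Let $\Xi$ be a random vector with finitely many values. There is a variable $Z$ with finitely many values, generated from $\Xi$ and independent randomness, such that $\Xi$ is subgaussian with variance $1$ given $Z$, and $I(Z;\Xi)\le\frac12\LL{\E[\Xi|Z]}^2$.
\end{lemma}

\begin{proof}
Let $k_z(y)=\exp(\ip yz-\|z\|_2^2/2)$, regarded as a function on the range of $\Xi$. Together with $0$, these functions form a compact set. Let $h=\sum_i\alpha_ik_{z_i}$, with $\alpha_i>0$ and $\sum\alpha_i=1$, maximize $\E\log h(\Xi)$ over its convex hull.

By optimality, $\psi(z)=\E[k_z(\Xi)/h(\Xi)]\le1$ for all $z$. Since $\sum\alpha_i\psi(z_i)=1$, we have $\psi(z_i)=1$. Define $\P(Z=z_i|\Xi)=\alpha_ik_{z_i}(\Xi)/h(\Xi)$. Then $\P(Z=z_i)=\alpha_i$ and
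\[
\E\big[e^{\ip u{\Xi-z_i}-\|u\|_2^2/2}\,\big|\,Z=z_i\big]=\psi(z_i+u)\le1 .
\]
This gives $\E[\Xi|Z]=Z$ and the subgaussian bound. Finally,
\[
I(Z;\Xi)=\E\log k_Z(\Xi)-\E\log h(\Xi)\le\tfrac12\LL Z^2,
\]
because $k_0=1$ is a competitor for $h$.
\end{proof}

We begin the proof of Proposition~\ref{prop:core}. Let $\xi$ and $\xi'$ be the conditional expectations of $G$ and $G'$ with respect to a finite partition of their range. Choose it so fine that $\LL{\xi-G}\le1$. Let $X\in\cA$ be a function of $(\xi,\xi')$ that maximizes $\ip{A\xi}{A\xi'}$. As the partition can be arbitrarily fine, it suffices to bound $\E\ip{X\xi}{X\xi'}$.

We construct finite $\sigma$-algebras $\cH_0\subset\dots\subset\cH_J$, with conditional expectations $\E_t$. Put $\cH_t=\cH_J$ for $t>J$, and
\[
X_t=\E_tX,\quad\Delta_t=X_t-X_{t-1},\quad\xi_t=\E_t\xi,\quad Y_t=(X-X_{t-1})\xi,\quad y_t=\E_tY_t .
\]
A prime denotes the same object formed with $\xi'$. At $t=-1$ the $\sigma$-algebra is trivial, and all matrices and vectors are defined to be zero.

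For $0\le t<J$, let $P_t$ be the orthogonal projection onto the span of
\begin{itemize}
\item the vectors $X_u\xi_u$, $X_u\xi_u'$, $y_u$, $y_u'$ with $u\le t$, and
\item the $2^{u+L}$ leading left singular vectors of $X_u$ (all of them, if there are fewer) for $0\le u\le t-L$.
\end{itemize}
Define $P_t^+$ in the same way, but with the singular vectors for all $u\le t$. For $t\ge J$, both projections are the identity. Put $Q_t=P_t-P_{t-1}$ and $Q_t^+=P_t^+-P_{t-1}^+$. For $t<J$ we have
\begin{equation}\label{eq:flags}
P_t\le P_t^+\le P_{t+L},\quad\operatorname{rank}P_t\le6\cdot2^t,\quad\|X_t-P_t^+X_t\|\le R\,2^{-(t+L)/2}.
\end{equation}

To obtain $\cH_t$ from $\cH_{t-1}$, first adjoin the index of a ball of radius $\rho_t$ that contains $X$. For $t=J$, adjoin $X$ itself. Then, on each atom, apply Lemma~\ref{lem:spread} to the concatenation $\Xi_t$ of the vectors
\[
\frac\xi2,\qquad\frac{2^{t/2}Y_t}{\Lambda},\qquad\frac{\sqrt{6\cdot2^t}\;Q_{t-1}Y_t}{\LL{Q_{t-1}Y_t}}
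\]
and their primed versions, with $0/0=0$. Adjoin the resulting variable $Z$.

Let $I_t=I(\cH_t;(G,G'))$. Everything is generated from $(\xi,\xi')$ and independent randomness, so $\xi_t=\E_tG$. By (G1), $\LL{(\xi_t,\xi_t')}^2\le2I_t$. Also $\LL{Y_t}\le2W$. The chain rule gives
\[
I_t\le I_{t-1}+2^t+\tfrac12\LL{\E_t\Xi_t}^2\le I_{t-1}+C2^t+\tfrac14I_t .
\]
By induction, $I_t\le C2^t$. Since $\xi'$ is independent of $G$, (G1) provides a standard Gaussian vector $G_t$, independent of $(\cH_t,\xi')$, with
\begin{equation}\label{eq:transport}
\LL{\xi-G_t}\le C2^{t/2},\qquad\LL{\xi_t}\le C2^{t/2}.
\end{equation}

Set $\rho_{-1}=1$, $\rho_t=0$ for $t\ge J$, and $b_t=2^{t/2}\rho_t$. Then
\begin{equation}\label{eq:radii}
\|X_u-X_t\|\le2\rho_t\quad(u\ge t),\qquad\sum_tb_t^2\le2\Gamma_0^2 .
\end{equation}
All estimates below also hold with $\xi$ and $\xi'$ exchanged.

\subsection{Nearby scales}

Write $X=\sum_\nu q(\nu)A_\nu$, with a probability vector $q$ determined by $X$. Let $q_t=\E_tq$, and let $\kappa_t$ be the expected entropy of $q_t$ relative to the uniform vector. Then $0\le\kappa_t\le\log N$, and $\E D(q_u\|q_t)=\kappa_u-\kappa_t$ for $u\ge t\ge0$.

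\begin{lemma}\label{lem:near}
\begin{enumerate}
\item[(a)] If $0\le t\le u$ and $v$ is determined by $(\cH_t,\xi')$, then
\[
\E\ip{(X_u-X_t)\xi}{v}\le C\big(\sqrt{\kappa_u-\kappa_t}+b_t\big)\LL v .
\]
\item[(b)] For $0\le t<J$, let $U_t$ be determined by $(\cH_t,\xi')$, and let $U_{-1}=0$. Suppose that $\sum_t\LL{U_t-U_{t-1}}^2\le V^2$ and $\sum_t\LL{U_t}^2\le LV^2$. Then
\[
\sum_t\E\ip{\Delta_{t+1}\xi}{U_t}\le C\Gamma_1V.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:transport} and \eqref{eq:radii}, replacing $\xi$ by $G_t$ costs at most $Cb_t\LL v$. Given $(\cH_t,\xi')$, the variables $\eta_\nu=\ip{(A_\nu-X_t)G_t}v$ are centered Gaussian with variance at most $4\|v\|_2^2$. For $\theta>0$, \eqref{eq:DV} and Jensen's inequality give
\[
\theta\,\E\sum_\nu q_u(\nu)\eta_\nu\le\kappa_u-\kappa_t+\E\log\sum_\nu q_t(\nu)e^{\theta\eta_\nu}\le\kappa_u-\kappa_t+2\theta^2\LL v^2 .
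\]
Now optimize over $\theta$.

(b) Choose a residue class modulo $L$ on which $\LL{U_t}^2$ sums to at most $V^2$. Put $v_t=U_t$ on this class and $v_t=U_t-U_{t-1}$ elsewhere. Let $t^+$ be the first member of the class after $t$. The sum in question equals $\sum_t\E\ip{(X_{t^+}-X_t)\xi}{v_t}$. Apply (a) and Cauchy--Schwarz, using $\sum_t(\kappa_{t^+}-\kappa_t)\le L\log N$.
\end{proof}

\subsection{Distant scales}

For $1\le t\le J$ put $w_t=\E_tY_{t-1}-\E_{t-1}Y_{t-1}$, and put $w_t=0$ for $t>J$. Given $\cH_{t-1}$, the vector $w_t$ is centered and subgaussian with variance $\Lambda^22^{1-t}$, by the construction and Jensen's inequality.

\begin{lemma}\label{lem:far}
We have $\sum_t\LL{w_t}^2\le C\Gamma_1^2$.
\end{lemma}

\begin{proof}
Call the sum $V^2$. Then
\[
V^2=\sum_t\E\ip{Y_{t-1}}{w_t}=\sum_{t<u}\E\ip{\Delta_u\xi}{w_t}+\sum_t\E\ip{(X_t-X_{t-2})\xi_t}{w_t}.
\]
The last sum is at most $C\Gamma_0V$, by \eqref{eq:transport} and \eqref{eq:radii}.

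Divide the indices $1,\dots,J$ into the blocks $((i-1)L,iL]$, $i\ge1$. Let $\mathbf w_i$ and $\mathbf D_i$ be the sums of $w_t$ and $\Delta_t$ over block $i$. Consider the pairs $t<u$ with $t$ in the first block, or with $t$ and $u$ in equal or adjacent blocks. By Lemma~\ref{lem:near}(a) and Cauchy--Schwarz, they contribute at most $C\Gamma_1V$. Hence
\begin{equation}\label{eq:V}
V^2\le C\Gamma_1V+\Sigma,\qquad\Sigma=\sum_{2\le i\le j-2}\E\ip{\mathbf D_j\xi}{\mathbf w_i}.
\end{equation}

\emph{Separating the blocks.} Give the blocks independent uniform colors from $\{0,1,2\}$. Put $i\ge2$ into $\cI$ if blocks $i-1,i$ have colors $0,1$, and into $\cJ$ if they have colors $0,2$. No two elements of $\cI\cup\cJ$ are adjacent. Each pair $(i,j)$ in $\Sigma$ lies in $\cI\times\cJ$ with probability $1/81$. We can therefore fix a coloring with
\begin{equation}\label{eq:color}
\Sigma\le81\sum_{j\in\cJ}\E\ip{\mathbf D_j\xi}{v_j},\qquad v_j=\sum_{i\in\cI,\ i<j}\mathbf w_i .
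\end{equation}
Let $v=\sum_{i\in\cI}\mathbf w_i$. By orthogonality, $v$, $v_j$ and $\mathbf w_i$ have $L_2$ norm at most $V$.

\emph{A new coupling.} Let $h_j$ be the random atom of $\cH_{jL}$. We couple the path $(h_j)$ with a standard Gaussian vector $\tilde G$, keeping the law of the path. We write $\tilde\E$ for expectation in this coupling, and $\tilde I_j=I(h_j;\tilde G)$.

Draw $h_0$ independently of $\tilde G$. For $j\notin\cJ$, draw $h_j$ from its law given $h_{j-1}$, with fresh randomness.

Now let $j\in\cJ$. In the original space, $\xi$ is subgaussian with variance $4$ given $h_{j-1}$. Apply (G2) conditionally on $h_{j-1}$, generating $G^\circ$ from $(h_{j-1},\xi)$ and fresh randomness. Then $G^\circ$ is independent of $h_{j-1}$. Since $\mathbf D_j$ has conditional mean zero, and by data processing,
\[
\E\ip{\mathbf D_j\xi}{v_j}=C_*\E\ip{\mathbf D_jG^\circ}{v_j},\qquad I(h_j;G^\circ|h_{j-1})\le I(h_j;\xi|h_{j-1})\le C2^{jL}.
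\]
In the new space, (G1) gives a standard Gaussian vector $\tilde G_j$, independent of $h_{j-1}$, with $\LL{\tilde G-\tilde G_j}^2\le2\tilde I_{j-1}$. Draw $h_j$ from its original conditional law given $h_{j-1}$ and $G^\circ=\tilde G_j$. Then $(h_j,\tilde G_j)$ has the same law as $(h_j,G^\circ)$.

The information $\tilde I_j$ grows by at most $C2^{jL}$ at a step $j\in\cJ$, and does not change at other steps. Recall that $2^L\ge\Lambda^4$ and $J\le C\Lambda$. For $j\in\cI\cup\cJ$ we have $j-1\notin\cJ$, and so
\begin{equation}\label{eq:gap}
\tilde I_{j-1}\le C2^{(j-2)L},\qquad\|\mathbf D_j\|\,\tilde I_{j-1}^{1/2}\le C\Lambda2^{-L/2}\le C/J .
\end{equation}

At steps $j\notin\cJ$, both $\mathbf D_j$ and $\mathbf w_j$ are centered given $(h_{j-1},\tilde G)$. Therefore
\[
\tilde\E\ip{X\tilde G}v=\sum_{i\in\cI}\tilde\E\ip{\mathbf D_i\tilde G}{\mathbf w_i}+\sum_{j\in\cJ}\tilde\E\ip{\mathbf D_j\tilde G}{v_j}.
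\]
In the first sum we may replace $\tilde G$ by $\tilde\E[\tilde G|h_{i-1}]$. By (G1) and \eqref{eq:gap}, each term then has modulus at most $CV/J$. In the second sum, replacing $\tilde G$ by $\tilde G_j$ changes each term by at most $CV/J$. With \eqref{eq:color}, and since $X$ lies in the convex hull of the $A_\nu$, we obtain
\begin{equation}\label{eq:Sigma}
\Sigma\le CV+81C_*\,\tilde\E\max_\nu\ip{A_\nu\tilde G}v .
\end{equation}

\emph{Bounding the maximum.} Fix $0<\theta\le1$ and $i\in\cI$. Given $h_{i-1}$, the vector $\mathbf w_i$ is centered and subgaussian with variance $\tau=2\Lambda^22^{-(i-1)L}$. Put $p=\lfloor1/(4\tau)\rfloor\ge2^{(i-1)L}/(16\Lambda^2)$. For a fixed vector $z$, define
\[
\Phi_{i,\nu}(h,z)=\E\big[\exp\big(\theta\ip{A_\nu z}{\mathbf w_i}-\theta^2\|\mathbf w_i\|_2^2\big)\,\big|\,h_{i-1}=h\big].
\]
Let $w^1,\dots,w^p$ be independent, with the law of $\mathbf w_i$ given $h_{i-1}=h$. Integrating over a standard Gaussian $z$ gives
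\[
\E_z\Phi_{i,\nu}(h,z)^p\le\E\exp\Big(\frac{\theta^2}2\Big\|\sum_aw^a\Big\|_2^2-\theta^2\sum_a\|w^a\|_2^2\Big)\le1 .
\]
For the last inequality, note that for fixed $S$ and $0\le\alpha\le\theta^2$,
\[
\E\exp\big(\alpha\|S+w^a\|_2^2-\theta^2\|w^a\|_2^2\big)\le\exp\big((\alpha+2\alpha^2\tau)\|S\|_2^2\big).
\]
Integrate out the $w^a$ one at a time, starting from $\alpha=\theta^2/2$. The coefficient never exceeds $\theta^2$, because $2p\theta^4\tau\le\theta^2/2$.

Apply \eqref{eq:DV} to the joint law of $(h_{i-1},\tilde G)$ and the product of its marginals. With \eqref{eq:gap}, this gives
\[
\tilde\E\max_\nu\log\Phi_{i,\nu}(h_{i-1},\tilde G)\le\frac{\tilde I_{i-1}+\log N}p\le C\Lambda^32^{-L}\le C/J .
\]
Steps in $\cI$ are conditionally independent of $\tilde G$. So for each $\nu$, the product
\[
\prod_{i\in\cI}\frac{\exp\big(\theta\ip{A_\nu\tilde G}{\mathbf w_i}-\theta^2\|\mathbf w_i\|_2^2\big)}{\Phi_{i,\nu}(h_{i-1},\tilde G)}
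\]
has expectation $1$. The expected maximum over $\nu$ of its logarithm is thus at most $\log N$. Hence
\[
\theta\,\tilde\E\max_\nu\ip{A_\nu\tilde G}v\le\log N+\theta^2V^2+C .
\]
By \eqref{eq:V} and \eqref{eq:Sigma}, $V^2\le C\Gamma_1V+C\theta^{-1}\log N+C\theta V^2$. Taking $\theta$ to be a small universal constant finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:core}}

We first show that the vectors $r_t=Q_t(X-X_t)\xi$ satisfy
\begin{equation}\label{eq:rem}
\sum_{t=0}^J\LL{r_t}^2\le C\Gamma_1^2 .
\end{equation}
Clearly $r_J=0$. For $t<J$ we have $r_t=Q_tY_{t+1}$. Given $\cH_{t+1}$, this vector lies in a space of dimension at most $6\cdot2^t$ and is subgaussian with variance $\LL{r_t}^2/(12\cdot2^t)$. Hence $\LL{r_t-\E_{t+1}r_t}^2\le\frac12\LL{r_t}^2$. Since $Q_ty_{t-1}=0$,
\[
\LL{r_t}^2\le2\LL{Q_ty_{t+1}}^2\le2\LL{y_{t+1}-y_{t-1}}^2 .
\]
For $t\ge1$ we have $y_t-y_{t-1}=w_t-\Delta_{t-1}\xi_t$ and $\LL{\Delta_{t-1}\xi_t}\le Cb_{t-2}$. By Lemma~\ref{lem:near}(a),
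\[
\LL{y_0}^2=\E\ip{(X-X_0)\xi}{y_0}+\E\ip{X_0\xi_0}{y_0}\le C\Gamma_1\LL{y_0}.
\]
So \eqref{eq:rem} follows from Lemma~\ref{lem:far}.

The $Q_t$ are mutually orthogonal and sum to the identity. Hence \eqref{eq:rem} gives $\sum_t\LL{Q_tX_t\xi}^2\le C(W+\Gamma_1)^2$, and
\[
\E\ip{X\xi}{X\xi'}\le\sum_t\E\ip{Q_tX_t\xi}{X_t\xi'}+C\Gamma_1(W+\Gamma_1).
\]
Let $\Pi_t=P_t^+-P_t$ and $U_t=\Pi_tX_t\xi$. Then $\Pi_{-1}=\Pi_J=0$ and $Q_t=Q_t^++\Pi_{t-1}-\Pi_t$. Summation by parts gives
\begin{align}
\sum_t\ip{Q_tX_t\xi}{X_t\xi'}
&=\sum_t\ip{Q_t^+X_t\xi}{Q_t^+X_t\xi'}+\sum_t\ip{\Pi_{t-1}\Delta_t\xi}{\Pi_{t-1}\Delta_t\xi'}\notag\\
&\quad+\sum_t\ip{\Delta_{t+1}\xi}{U_t'}+\sum_t\ip{U_t}{\Delta_{t+1}\xi'}.\label{eq:parts}
\end{align}

Let $B_t$ denote either $Q_t^+X_t$ or $\Pi_{t-1}\Delta_t$. In both cases $B_t$ is $\cH_t$-measurable, and by \eqref{eq:flags} and \eqref{eq:radii},
\[
\|B_t\|\le a_t:=2\rho_{t-1}+R\,2^{-(t-1+L)/2},\qquad\sum_{t=0}^J2^ta_t^2\le C\Gamma_0^2 .
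\]
Moreover, $\sum_t\E\|B_t\|_F^2\le R^2$. In the first case this holds because $B_t=\E_t[Q_t^+X]$, and in the second because the $\Delta_t$ are orthogonal. By \eqref{eq:transport},
\begin{gather*}
\LL{B_t\xi}\le(\E\|B_t\|_F^2)^{1/2}+C2^{t/2}a_t,\\
\E\ip{B_t\xi}{B_t\xi'}=\E\ip{B_t(\xi-G_t)}{B_t\xi'}\le C2^{t/2}a_t\LL{B_t\xi'} .
\end{gather*}
So the first two sums in \eqref{eq:parts} have expectation at most $C\Gamma_0(R+\Gamma_0)$.

For the last two sums we use Lemma~\ref{lem:near}(b). Since
\[
U_t-U_{t-1}=\Pi_{t-1}\Delta_t\xi+Q_t^+X_t\xi-Q_tX_t\xi,
\]
the preceding bounds give $\sum_t\LL{U_t-U_{t-1}}^2\le C(R+W+\Gamma_1)^2$. Also $\Pi_tX_t\xi_t=0$, and $\xi$ is subgaussian with variance $4$ given $\cH_t$. Therefore
\[
\sum_t\LL{U_t}^2\le4\sum_t\E\|\Pi_tX_t\|_F^2\le4\sum_t\E\|(P_{t+L}-P_t)X\|_F^2\le4LR^2 .
\]
The last two sums in \eqref{eq:parts} thus have expectation at most $C\Gamma_1(R+W+\Gamma_1)$. This proves Proposition~\ref{prop:core}.

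\section{Probability estimates}\label{sec:prob}

Theorem~\ref{thm:main}(b) follows from \eqref{eq:moments} with $p=u$ and Markov's inequality.

For part (c) we use Sudakov minoration for Rademacher processes \cite[Chapter 6]{Tal}. If $v_1,\dots,v_m\in\R^n$ have mutual Euclidean distances at least $1$ and $\|v_j\|_\infty\le n^{-1/2}$, then
\begin{equation}\label{eq:sudakov}
\E\max_j\operatorname{Re}\ip\epsilon{v_j}\ge c\min\{\sqrt{\log m},\sqrt n\}.
\end{equation}
For a Steinhaus sequence, the conditional expectation of $\epsilon$ given the signs of its real parts is $2/\pi$ times a Rademacher sequence. So lower bounds for expectations of norms, and \eqref{eq:sudakov} itself, carry over by Jensen's inequality.

Let $\hat\epsilon(j)=n^{-1/2}\sum_q\epsilon_q\omega^{-qj}$ and $r=\lfloor\log_3(n/s)\rfloor\ge1$. Define
\[
Z=\max_{|E|=r}\Big(\sum_{j\in E}|\hat\epsilon(j)|^2\Big)^{1/2}.
\]
The vectors $n^{-1/2}(\cos(2\pi qj/n))_q$, $0<j<n/2$, have mutual distance $1$. Choose $r$ disjoint groups of at least $\sqrt n$ such frequencies. By \eqref{eq:sudakov}, the expected maximum of $|\hat\epsilon|$ on each group is at least $c\sqrt{\log n}$. Hence $\E Z\ge c\sqrt{r\log n}$.

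The function $Z$ is convex and $1$-Lipschitz in $\epsilon$. Talagrand's concentration inequality \cite{Led} gives $\P(|Z-\E Z|>u)\le Ce^{-cu^2}$. So $Z^2\ge c\,r\log n$ with probability at least $1-Cn^{-c}$.

Let $E$ attain the maximum in $Z$. Divide the unit circle into three equal arcs. Classify each $k\in\Z_n$ by the arcs that contain the numbers $\omega^{-kj}$, $j\in E$. Since $n/3^r\ge s$, some class contains a set $S$ of size $s$. For this set, $|\sum_{k\in S}\omega^{-kj}|\ge s/2$ for every $j\in E$.

Let $x$ equal $s^{-1/2}$ on $S\times\{0\}$ and zero elsewhere. By Parseval's identity,
\[
1+\delta_s\ge\|\Psi_gx\|_2^2=\frac1{ns}\sum_j|\hat\epsilon(j)|^2\Big|\sum_{k\in S}\omega^{-kj}\Big|^2\ge\frac{s}{4n}Z^2 .
\]
Since $r\ge c\log(n/s)$, this proves Theorem~\ref{thm:main}(c).

\end{document}
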